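\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1}: \textit{#2}\par\smallskip}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Injrad}{Injrad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
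\DeclareMathOperator{\bmo}{bmo}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Dist}{dist}

\begin{document}

\title[Endpoint regularity under Ricci and injectivity radius bounds]{Endpoint regularity of spaces with synthetic Ricci bounds and positive injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Honda and Zhang proved that an $\RCD(K,N)$ space with positive injectivity radius is a manifold whose metric and density lie in $W^{1,p}_{\rm loc}$ for all $p<\infty$. We study the endpoint $p=\infty$. When the density is constant, we prove that the metric is uniformly Lipschitz in harmonic charts. This also sharpens the Anderson--Cheeger theorem for smooth manifolds, and it cannot be improved to $C^1$ in any chart. For a general density, we prove that the density and, in suitable charts, the metric have modulus of continuity $r\sqrt{\log(1/r)}$. This modulus is optimal for the density. In dimensions at least five the exponent of the logarithm is optimal for the metric, whichever chart is used. In particular, a Lipschitz Riemannian structure need not exist.
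\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the exact regularity imposed on a space by lower bounds on its Ricci curvature and its injectivity radius. The existing theory stops just short of Lipschitz continuity. We show that the Lipschitz estimate holds in the absence of a weight and fails in the presence of one, and we find the power of the logarithm by which it fails.

\subsection{Background}
Anderson and Cheeger \cite{AC} proved that on a Riemannian manifold with $\Ric\ge K$ and injectivity radius at least $\iota$, the metric has uniform $W^{1,p}$ and $C^{0,\alpha}$ bounds in harmonic charts, for all $p<\infty$ and $\alpha<1$. Taylor \cite{T} refined the regularity of limits of such manifolds to the Zygmund and $\bmo$ scale, which corresponds to the modulus of continuity $r\log(1/r)$. Under similar hypotheses, Brocks \cite{B} and Dai--Wei \cite{DW} obtained integral estimates along single geodesics, and from them bounds for Jacobi fields.

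Recently, Honda and Zhang \cite[Theorem 1.1]{HZ} extended the Anderson--Cheeger theorem to $\RCD(K,N)$ spaces $(X,\dist,\meas)$. If $X$ has essential dimension $n$ and locally positive injectivity radius, then $X$ is an $n$-manifold and $\meas=e^{-f}\haus^n$. Moreover, the Riemannian metric $g$ and the weight $f$ belong to $W^{1,p}_{\rm loc}\cap C^{0,\alpha}_{\rm loc}$ for all $p<\infty$ and $\alpha<1$, in distance charts and in harmonic charts. They reach Lipschitz regularity under an additional hypothesis of sectional type, namely an upper or a lower curvature bound in the sense of Alexandrov.

\subsection{Main regularity results}
These results leave two questions.
\begin{enumerate}
\item[(Q1)] Can one take $p=\infty$ and $\alpha=1$ without any hypothesis on sectional curvature?
\item[(Q2)] If not, what is the correct modulus of continuity of $g$ and $f$?
\end{enumerate}
Our standing assumption is that
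\begin{equation}\label{standing}
X\text{ is }\RCD(K,N)\text{ with }N<\infty,\text{ of essential dimension }n\ge2,\quad \Injrad(B_1(x_0))\ge\iota>0.
\end{equation}
A \emph{chart} is a locally bi-Lipschitz homeomorphism from an open subset of $X$ onto an open subset of $\R^n$. It is \emph{harmonic} if its components are annihilated by the Laplacian $\Delta$ of $(X,\dist,\meas)$. It is \emph{$g$-harmonic} if they are annihilated by the Laplace--Beltrami operator $\Delta_g=\Delta+\langle\nabla f,\nabla\cdot\rangle$. For small $r>0$ we write
\[
\omega_\nu(r):=r\log^\nu(1/r).
\]

The first theorem answers (Q1) positively when there is no weight. It covers non-collapsed $\RCD$ spaces and smooth Riemannian manifolds.

\begin{theorem}[Lipschitz regularity]\label{t:lip}
There exist $r_0>0$ and $C<\infty$, depending only on $K,N,\iota$, with the following property. Assume \eqref{standing}, and assume that $f$ is constant on $B_1(x_0)$. Then $B_{r_0}(x_0)$ carries a $2$-bi-Lipschitz harmonic chart in which
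\[
|g_{ij}(x)-g_{ij}(y)|\le C\,\dist(x,y).
\]
Moreover, $g$ is locally Lipschitz in every harmonic chart in $B_1(x_0)$.
\end{theorem}

To our knowledge this is new already for smooth manifolds, where it has the following form.

\begin{corollary}[$C^1$-harmonic radius]\label{c:smooth}
Let $(M^n,g)$ be a complete Riemannian manifold with $\Ric\ge K$ and injectivity radius at least $\iota$. There exist $r_0$ and $C$, depending only on $n,K,\iota$, such that every ball $B_{r_0}(x)$ carries harmonic coordinates with $g_{ij}(x)=\delta_{ij}$ and $|\p_kg_{ij}|\le C$. Furthermore, every harmonic function $u$ on $B_1(x)$ satisfies $|\Hess_u|(x)\le C\sup|u|$.
\end{corollary}

The second theorem adds no hypothesis to those of \cite{HZ}.

\begin{theorem}[Endpoint regularity with a weight]\label{t:weight}
Assume \eqref{standing}.
\begin{enumerate}
\item In every chart in $B_1(x_0)$ whose components have locally bounded Laplacian, $\p g$ and $\p f$ belong to $\bmo_{\rm loc}$. In particular, $g$ locally has modulus of continuity $O(\omega_1)$ in harmonic charts and in the distance charts of \cite{HZ}.
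\item There exist $r_0$ and $C$, depending only on $K,N,\iota$, and a $2$-bi-Lipschitz $g$-harmonic chart on $B_{r_0}(x_0)$, in which
\[
|f(x)-f(y)|+|g_{ij}(x)-g_{ij}(y)|\le C\,\omega_{1/2}(\dist(x,y)).
\]
\end{enumerate}
\end{theorem}

\subsection{Main results on sharpness}
In general the answer to (Q1) is negative, even if the chart may be chosen freely.

\begin{theorem}[Sharpness]\label{t:sharp}
Let $n\ge2$ and $N>n$. There are spaces $X$ of essential dimension $n$ with $\Injrad(X)\ge\frac12$, and points $o\in X$, of each of the following kinds.
\begin{enumerate}
\item $X$ is a non-collapsed $\RCD(-1,n)$ space, and $g$ is not $C^1$ in any chart around $o$.
\item For a prescribed modulus of continuity $\omega$ with $\omega(r)/\omega_{1/2}(r)\to0$ as $r\to0$, $X$ is an $\RCD(-1,N)$ space, and $f$ does not have modulus $O(\omega)$ on any neighborhood of $o$.
\item Provided that $n\ge5$, $X$ is an $\RCD(-1,N)$ space, and there is no chart around $o$ in which $g$ has modulus $O(\omega_\nu)$ for some $\nu<\frac12$.
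\end{enumerate}
\end{theorem}

The modulus $\omega_1$ in Theorem \ref{t:weight}(1) is also optimal for harmonic charts; see Section \ref{ss:flat}. Two points are left open. We do not decide whether Theorem \ref{t:lip} holds in distance charts, nor whether Theorem \ref{t:sharp}(3) holds for $n\le4$.

\subsection{Strategy of the proof and organization of the paper}
After rescaling, $\mu=\Ric+\Hess_f+g$ is a non-negative tensor-valued measure. In harmonic charts it equals $-\frac12\Delta g$ up to lower order terms, so a pointwise bound for $\p g$ follows from
\begin{equation}\label{potential}
\int r^{1-n}\tr\mu\le C,
\end{equation}
where $r$ is the distance to the point in question. The Bochner formula for distance functions bounds the contribution of each dyadic annulus to \eqref{potential}, which misses by a logarithm. The injectivity radius also controls the integral of $\mu(\dot\gamma,\dot\gamma)$ along each geodesic $\gamma$. Averaging over the geodesics through a point removes the logarithm from one component:
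\begin{equation}\label{radialintro}
\int r^{1-n}\mu(\p_r,\p_r)\le C .
\end{equation}

The main observation is that the Bianchi identity recovers the other components. Testing it against a radial vector field is the device behind the Pohozaev--Schoen identity \cite{S}. When $f$ is constant, the field $r^{2-n}\p_r$ gives
\[
\int r^{1-n}\tr\mu=2(n-1)\int r^{1-n}\mu(\p_r,\p_r)+O(1),
\]
and \eqref{potential} follows. With a weight, \eqref{potential} is false, as $f=|x|$ on $\R^n$ shows. However, $\p f$ and $\p g$ can still be expressed through the mixed components $\mu(\p_r,\cdot)$. The Cauchy--Schwarz inequality then loses only the square root of the logarithm.

For the counterexamples we reduce the curvature and injectivity radius conditions to two linear inequalities. The example in Theorem \ref{t:sharp}(3) is built on a Venetian blind curve, of the kind used for projection problems in geometric measure theory (see \cite{F}). The holonomy around this curve is much larger than its length.

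Section \ref{s:pre} states what we use from \cite{HZ}. Section \ref{s:ricci} constructs $\mu$ and proves the $\bmo$ estimates. Section \ref{s:radial} proves \eqref{radialintro}, Section \ref{s:bianchi} completes the proofs of the regularity results, and Section \ref{s:examples} contains the examples.

\section{Preliminaries}\label{s:pre}

In Sections \ref{s:pre}--\ref{s:bianchi} we assume \eqref{standing}, and the positive constants $c,C$ depend only on $K,N,\iota$. Repeated indices are summed. The symbols $\p$, $D$, $\Div$, $\tr$ and $\Delta_0$ refer to the Euclidean structure of a chart, and from now on balls in a chart are Euclidean, with $B_r=B_r(0)$. We fix $q=4n$, so that $W^{1,q}\subset C^{0,1/2}$.

\subsection{Harmonic charts and geodesics}
Geodesics in $X$ are minimizing and have unit speed. The number $\Injrad(x)$ is the distance from $x$ to the set of points beyond which no geodesic from $x$ can be continued, and $\Injrad(A)=\inf_{x\in A}\Injrad(x)$. The following statement collects Theorem 4.4, Corollary 4.7 (with the formula for $\p f$ in its proof), Proposition 3.21, Theorem 3.23, Corollary 3.24 and Proposition 3.31 of \cite{HZ}.

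\begin{theorem}[Honda--Zhang]\label{t:HZ}
Multiply $\dist$ by a suitable constant depending only on $K,N,\iota$, and normalize $\meas$. Then $X$ is $\RCD(-1,N)$, the injectivity radius is at least $100$ within distance $100$ of $x_0$, and an $\frac{11}{10}$-bi-Lipschitz harmonic chart identifies a neighborhood of $x_0$ with $B_{10}\subset\R^n$, and $x_0$ with $0$. On $B_{10}$ the following hold.
\begin{enumerate}
\item Lengths of curves are computed by $g$, and $\meas=\theta\di x$ with $\theta=e^{-f}\sqrt{\det g}$. Moreover, $\|g\|_{W^{1,q}}+\|f\|_{W^{1,q}}\le C$.
\item A function $u$ with locally bounded Laplacian belongs to $W^{2,q}_{\rm loc}$, and
\[
\Delta u=\theta^{-1}\p_i(\theta g^{ij}\p_ju)=g^{ij}\p_{ij}u,\qquad (\Hess_u)_{ij}=\p_{ij}u-\Gamma_{ij}^k\p_ku .
\]
\item Every $u$ in $\mathcal U:=\{\dist(z,\cdot):20\le\dist(z,x_0)\le40\}$ satisfies $|\nabla u|=1$ and $\|\Delta u\|_{L^\infty}+\|u\|_{W^{2,q}}\le C$.
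\end{enumerate}
\end{theorem}

We call this chart the \emph{initial chart}. We also use Gigli's Bochner inequality \cite[Theorem 3.3.8]{G} in its local form (see \cite[Section 2.4]{HZ}): if $u$ is harmonic on an open set and $\phi\ge0$ is Lipschitz with compact support there, then
\begin{equation}\label{gigli}
-\frac12\int\langle\nabla\phi,\nabla|\nabla u|^2\rangle\di\meas\ge\int\phi\left(|\Hess_u|^2-|\nabla u|^2\right)\di\meas .
\end{equation}

\begin{lemma}[Geodesics]\label{l:geod}
Let $x\in B_8$. Every short geodesic issuing from $x$ extends in both directions, and is an integral curve of $\nabla u$ for some $u\in\mathcal U$. These geodesics are uniformly $C^{1,1/2}$ near $x$, and their initial velocities are dense in the unit sphere of $g(x)$.
\end{lemma}

\begin{proof}
By the injectivity radius bound and completeness, the geodesic extends to one of length $60$ with midpoint $x$. Let $u$ be the distance from its starting point. Then $\di u(\dot\gamma)=1=|\dot\gamma|=|\nabla u|$, so $\dot\gamma=\nabla u$, and $\nabla u$ is bounded in $C^{0,1/2}$. Consequently, for a unit vector $v$, a geodesic from $x$ to $x+sv$ has initial velocity $v+O(s^{1/2})$.
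\end{proof}

\subsection{Functions of bounded mean oscillation}
For a ball $B$ put $\|w\|_{\bmo(B)}=\|w\|_{L^1(B)}+\sup_{B'\subset B}\fint_{B'}|w-w_{B'}|$, where $w_{B'}$ is the mean over the ball $B'$. We use the following standard facts. The space $\bmo$ is preserved by multiplication by H\"older functions and, locally, by bi-Lipschitz changes of variables. If $\|w\|_{\bmo}\le C$, then $\fint_{B_r(x)}|w|\le C\log(1/r)$ for small $r$, and $\int e^{c|w|}\le C$ by the John--Nirenberg inequality. Finally, the Poincar\'e inequality and summation over dyadic radii give
\begin{equation}\label{morrey}
\fint_{B_r(x)}|\p w|\le C\log^\nu\frac1r\ \text{ for all small }r\quad\Longrightarrow\quad\fint_{B_r(x)}|w-w(x)|\le C\omega_\nu(r).
\end{equation}
If this holds at all points, then $w$ has modulus of continuity $C\omega_\nu$.

\begin{lemma}[Campanato-type estimate]\label{l:camp}
Let $2\le R\le10$ and $\|w\|_{W^{1,2}(B_R)}\le C$. Suppose that on each ball $B_r(x)\subset B_R$ with $r\le1$ one can write
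\[
g^{ij}(x)\p_{ij}w=\sigma+\Div E,\qquad|\sigma|(B_r(x))\le Cr^{n-1},\qquad\fint_{B_r(x)}|E|^2\le C,
\]
where $\sigma$ is a signed measure. Then $\|\p w\|_{\bmo(B_{R-1})}\le C$.
\end{lemma}

\begin{proof}
Let $w_1$ solve the same constant coefficient equation on $B_r(x)$ with zero boundary values. The gradient bound for the Green function and the energy estimate give $\fint_{B_r(x)}|\p w_1|\le C$. Let $o(r)$ be the mean oscillation of $\p w$ on $B_r(x)$. Interior estimates for $w-w_1$ give $o(\kappa r)\le C\kappa\,o(r)+C\kappa^{-n}$ for $\kappa\le\frac12$. Fix $\kappa$ with $C\kappa\le\frac12$ and iterate.
\end{proof}

\section{The Ricci measure and \texorpdfstring{$\bmo$}{bmo} estimates}\label{s:ricci}

\subsection{The Ricci measure}
In a chart in which $g,f\in W^{1,q}$, the tensor $\Ric+\Hess_f$ is the distribution
\begin{equation}\label{ricci}
\mathbf R_{ij}=\p_k\Gamma^k_{ij}-\p_{ij}\log\theta+\Gamma_{ij}^k\p_k\log\theta-\Gamma^k_{il}\Gamma^l_{jk}.
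\end{equation}
For $u\in W^{2,q}$ and compactly supported $\phi\in W^{1,q}$ we have
\begin{equation}\label{bochner}
\langle\mathbf R_{ij},\phi\,\theta\,\nabla^iu\nabla^ju\rangle=\int\Big(-\tfrac12\langle\nabla\phi,\nabla|\nabla u|^2\rangle-\phi|\Hess_u|^2+\Delta u\langle\nabla\phi,\nabla u\rangle+\phi(\Delta u)^2\Big)\di\meas .
\end{equation}
Indeed, this is the Bochner identity for smooth $(g,f,\phi,u)$, and both sides are continuous in the stated norms. Put $\mu_{ij}:=\mathbf R_{ij}+g_{ij}$. Its positivity is a local case of a theorem of Mondino and Ryborz \cite{MR}; in a harmonic chart there is a short proof.

\begin{proposition}[Ricci measure]\label{p:mu}
In the initial chart, $\mu$ is a Radon measure with values in the non-negative symmetric matrices. For $u\in\mathcal U$ and compactly supported $0\le\phi\in W^{1,q}$,
\begin{equation}\label{key}
\int\phi\,\mu(\nabla u,\nabla u)+\int\phi|\Hess_u|^2\di x\le C\int\big(|\langle\nabla\phi,\nabla u\rangle|+\phi\big)\di x .
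\end{equation}
Moreover,
\begin{equation}\label{growth}
\tr\mu(B_r(x))\le Cr^{n-1}\qquad\text{for }x\in B_8,\ r\le1 .
\end{equation}
For continuous vector fields $V,W$, the measure $\theta\mu(V,W)$ is unchanged by $W^{2,q}$ changes of chart.
\end{proposition}

\begin{proof}
Apply \eqref{bochner} and \eqref{gigli} to the harmonic functions $u=\xi_ax^a$, $\xi\in\R^n$. They show that the matrix of distributions $\theta g^{ia}g^{jb}\mu_{ij}$ is non-negative, and hence a measure. Since $W^{1,q}$ is an algebra embedded in $C^0$, the same is true of $\mu$.

Inequality \eqref{key} follows from \eqref{bochner}, because $|\nabla u|=1$ and $|\Delta u|\le C$. By Lemma \ref{l:geod} there are $u_1,\dots,u_n\in\mathcal U$ whose gradients are almost orthonormal at $x$, and therefore on $B_c(x)$. Using a cut-off function for $B_r(x)$ in \eqref{key} and summing over the $u_i$ gives \eqref{growth} for small $r$. A covering gives it for $r\le1$. The last assertion follows by polarization, since the right-hand side of \eqref{bochner} does not depend on the chart.
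\end{proof}

\subsection{Linearization at a point}
For a symmetric tensor $h$ and a function $\varphi$ on a Euclidean domain, the linearization of \eqref{ricci} is
\begin{equation}\label{L}
L(h,\varphi)_{ij}:=-\tfrac12\Delta_0h_{ij}+\tfrac12(\p_ib_j+\p_jb_i)+\p_{ij}\varphi,\qquad b_j:=\p_kh_{jk}-\tfrac12\p_jh_{kk}.
\end{equation}
Differentiation gives the linearized Bianchi identity, valid for distributions:
\begin{equation}\label{bianchi}
\p_iL_{ij}=\p_jS,\qquad S:=\tfrac12(\tr L+\Delta_0\varphi).
\end{equation}

Consider a chart with coordinates $y$ in which $g$ is uniformly positive definite, $\|g\|_{W^{1,q}}+\|f\|_{W^{1,q}}\le C$ and $g_{ij}(0)=\delta_{ij}$. We call a distribution \emph{negligible} if it has the form
\[
E_0+\Div E,\qquad\|E_0\|_{L^{2n}}+\big\||y|^{-1/2}E\big\|_{L^{4n}}\le C .
\]

\begin{lemma}\label{l:lin}
In such a chart, put $L=L(g,f)$. Then $\mu-L$ is negligible. If the chart is harmonic, then $L+\frac12\Delta_0g$ is negligible. If it is $g$-harmonic, then $L+\frac12\Delta_0g-D^2f$ is negligible.
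\end{lemma}

\begin{proof}
The quadratic terms in \eqref{ricci} are bounded in $L^{2n}$. Replacing $g^{ij}$ by $\delta_{ij}$ in $\Gamma$ and in $\p\log\theta$ causes an error $O(|y|^{1/2}|\p g|)$. This proves the first claim. Up to errors $O(|y|^{1/2}(|\p g|+|\p f|))$ we have $\Delta y^j=-b_j-\p_jf$ and $\Delta_gy^j=-b_j$. Inserting these in \eqref{L} proves the other two.
\end{proof}

\subsection{The \texorpdfstring{$\bmo$}{bmo} estimates}
\begin{proposition}\label{p:bmo}
In the initial chart, $\p g$ and $\p f$ are bounded by $C$ in $\bmo(B_7)$. If $\|u\|_{W^{2,q}(B_7)}+\|\Delta u\|_{\bmo(B_7)}\le C$, then $\|\p^2u\|_{\bmo(B_6)}\le C$. The analogous interior estimate holds on smaller balls.
\end{proposition}

\begin{proof}
Fix $x\in B_8$ and make an affine change of variables after which $x=0$ and $g_{ij}(0)=\delta_{ij}$. By Lemma \ref{l:lin}, $\Delta_0g+2\mu=E_0+\Div E$ is negligible. H\"older's inequality gives $\int_{B_r}|E_0|\le Cr^{n-1/2}$ and $\fint_{B_r}|E|^2\le C$. In view of \eqref{growth}, Lemma \ref{l:camp} bounds $\p g$ in $\bmo(B_7)$. Harmonicity of the chart means that $\p_k\log\theta=-g_{kj}\p_ig^{ij}$, so $\p f$ is bounded in $\bmo(B_7)$ too.

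For $u$ as in the statement and a ball $B=B_r(x)\subset B_7$, write
\[
g^{ij}(x)\p_{ij}(\p_ku)=\p_k\big(\Delta u-(\Delta u)_B+(g^{ij}(x)-g^{ij})\p_{ij}u\big).
\]
The function in parentheses has bounded mean square on $B$, and Lemma \ref{l:camp} applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weight}(1)]
The statement is local, so we may compare the given chart $(u^1,\dots,u^n)$ with an initial chart. By Theorem \ref{t:HZ}(2) and Proposition \ref{p:bmo}, the transition map is a $C^{1,1/2}$ diffeomorphism with second derivatives in $\bmo_{\rm loc}$. The new inverse metric is $g^{ij}\p_iu^a\p_ju^b$. The claim follows from the chain rule and \eqref{morrey}.
\end{proof}

\section{Radial estimate for the Ricci measure}\label{s:radial}

On a smooth unweighted manifold, \eqref{radialintro} follows from the second variation formula and polar coordinates. Here $\mu$ is only a measure, so we replace geodesics by thin tubes. This requires non-smooth counterparts of the Jacobi field estimates in \cite{B,DW}. We work in the initial chart.

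\subsection{Gradient flows of distance functions}
Let $u\in\mathcal U$ and $V=\nabla u$. By Proposition \ref{p:bmo}, $V$ is log-Lipschitz on $B_6$. By Osgood's theorem it has a unique local flow $F_t$, and $u\circ F_t=u+t$.

\begin{proposition}[Bi-Lipschitz flow]\label{p:flow}
There is $\tau=\tau(K,N,\iota)>0$ such that for $|t|\le\tau$ the map $F_t$ changes the length of every Lipschitz curve in $B_3$ by a factor between $e^{-C\sqrt{|t|}}$ and $e^{C\sqrt{|t|}}$.
\end{proposition}

\begin{proof}
The first step is the known passage from exponential integrability of $DV$ to Sobolev regularity of the flow; compare \cite{ANS}.

\step{1}{$F_t$ belongs to $W^{1,q}(B_5)$ and distorts Lebesgue measure by a bounded factor.}
Let $g_\epsilon$, $\theta_\epsilon$ and $(\theta V)_\epsilon$ be mollifications. Put $V^\epsilon=(\theta V)_\epsilon/\theta_\epsilon$, and let $F^\epsilon_t$ be its flow. Since $\Div(\theta_\epsilon V^\epsilon)=(\theta\Delta u)_\epsilon$ is bounded, the Jacobian of $F_t^\epsilon$ lies in $[c,C]$. By uniqueness of integral curves, $F^\epsilon_t\to F_t$ uniformly. This gives the claim on measures.

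Let $H_\epsilon=\frac12|\mathcal L_{V^\epsilon}g_\epsilon|_{g_\epsilon}$, where $\mathcal L$ is the Lie derivative, and let $A_\epsilon=|\int_0^tH_\epsilon\circ F^\epsilon_s\di s|$. Gr\"onwall's inequality gives
\begin{equation}\label{gronwall}
|DF_t^\epsilon\,\xi|_{g_\epsilon}\le e^{A_\epsilon}|\xi|_{g_\epsilon}.
\end{equation}
The function $H_\epsilon$ is bounded by a mollification of $C(|\p V|+|\p g|+|\p\theta|)$. Hence $\int e^{cH_\epsilon}\le C$ on $B_{11/2}$, by the John--Nirenberg and Jensen inequalities. If $q\tau\le c$ and $\tau$ is small, Jensen's inequality in $s$ gives $\int_{B_5}e^{qA_\epsilon}\le C$. Thus $F_t^\epsilon$ is bounded in $W^{1,q}(B_5)$, uniformly in $\epsilon$ and $|t|\le\tau$.

\step{2}{For every smooth $\psi\ge0$ supported in $B_4$, the function $\phi=\int_{-\tau}^\tau\psi\circ F_{-t}\di t$ satisfies
\begin{equation}\label{transport}
\int\phi\,\mu(V,V)+\int\phi|\Hess_u|^2\di x\le C\int\psi\di x .
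\end{equation}}
By Step 1, $\phi\in W^{1,q}$, so $\phi$ is differentiable almost everywhere. Differentiating along the flow gives $\langle\nabla\phi,V\rangle=\psi\circ F_\tau-\psi\circ F_{-\tau}$. Now apply \eqref{key} and the bound on the distortion of measure.

\step{3}{Conclusion.}
Since $\psi$ is arbitrary, \eqref{transport} gives $\int_{-\tau}^\tau|\Hess_u|^2(F_sz)\di s\le C$ for almost every $z\in B_4$. Therefore $A:=|\int_0^t|\Hess_u|\circ F_s\di s|\le C\sqrt{|t|}$ almost everywhere on $B_4$.

We have $H_\epsilon\to|\Hess_u|$ in $L^2$. Approximating $|\Hess_u|$ by continuous functions and using Step 1, we get $A_\epsilon\to A$ in $L^2$. As $e^{A_\epsilon}$ is bounded in $L^q$, it converges to $e^A$ in $L^1$. By weak lower semicontinuity, \eqref{gronwall} yields $|DF_t\,\xi|_g\le e^{C\sqrt{|t|}}|\xi|_g$ almost everywhere. Since $g$ is continuous, this gives the upper bound for the lengths of all curves. The lower bound follows by considering $F_{-t}$.
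\end{proof}

\begin{corollary}[Tube estimate]\label{c:tube}
Let $x\in B_1$, and let $T_\epsilon$ be the $\epsilon$-neighborhood of $\{F_t(x):|t|\le\tau/2\}$. Then $\int_{T_\epsilon}\mu(V,V)\le C\epsilon^{n-1}$ for $\epsilon\le c$.
\end{corollary}

\begin{proof}
If $|y-F_{t_0}(x)|<\epsilon$, then $F_{-t}(y)\in B_{C\epsilon}(x)$ for $|t-t_0|\le\epsilon$. In \eqref{transport}, take $\psi=1$ on $B_{C\epsilon}(x)$ with $\int\psi\le C\epsilon^n$. Then $\phi\ge\epsilon$ on $T_\epsilon$.
\end{proof}

\subsection{Spreading of geodesics}
From here on we decrease $\tau$ when necessary.

\begin{lemma}\label{l:spread}
Let $x\in B_1$, and let $\sigma$ be a geodesic from $x$ whose initial velocity makes an angle $\alpha_0$ with $V(x)$. For $0<t\le\tau$, the point $\sigma(t)$ is within distance $Ct\sin\alpha_0$ of $\{F_s(x):|s|\le t\}$.
\end{lemma}

\begin{proof}
Subtract a constant so that $u(x)=0$, and let $\pi(y)=F_{-u(y)}(y)$ be the projection to $\{u=0\}$. For a Lipschitz curve $\zeta$ near $x$ with $|u\circ\zeta|\le t$, we have almost everywhere
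\begin{equation}\label{pyth}
|\zeta'|_g^2-((u\circ\zeta)')^2=e^{O(\sqrt t)}\,|(\pi\circ\zeta)'|_g^2 .
\end{equation}
To see this, move $\zeta(s+h)$ along the flow to the level set through $\zeta(s)$. The resulting point is $\zeta(s)+h(\zeta'-(u\circ\zeta)'V)+o(h)$. The squared norm of the vector in parentheses is the left-hand side of \eqref{pyth}. Now apply Proposition \ref{p:flow} to $F_{-u(\zeta(s))}$.

Let $\alpha(s)\in[0,\pi]$ be the angle between $\dot\sigma(s)$ and $V$; it is continuous in $s$. Put
\[
a(t)=\fint_0^t\cos\alpha,\qquad m(t)=\fint_0^t\sin\alpha,\qquad T=u(\sigma(t))=t\,a(t).
\]
By \eqref{pyth}, the curve $\pi\circ\sigma|_{[0,t]}$ has length $l\le e^{C\sqrt t}\,t\,m(t)$. Let $\bar\sigma:[0,1]\to\{u=0\}$ be its constant speed parametrization. The curve $s\mapsto F_{sT}(\bar\sigma(s))$ joins $x$ to $\sigma(t)$, and by \eqref{pyth} its squared speed is at most $T^2+e^{C\sqrt t}l^2$. As $\sigma$ is minimizing, $1\le a(t)^2+(1+C\sqrt t)m(t)^2$. Hence
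\[
\fint_0^t|\sin\alpha-m(t)|^2\le1-a(t)^2-m(t)^2\le C\sqrt t\,m(t)^2 .
\]
It follows that $m(t)\le(1+Ct^{1/4})m(t/2)$. Iteration gives $m(t)\le C\sin\alpha_0$. Finally, $\dist(\sigma(t),F_T(x))\le Cl$ by Proposition \ref{p:flow}.
\end{proof}

\subsection{The radial estimate}
\begin{theorem}\label{t:radial}
For every $x\in B_1$,
\[
\int_{B_{\tau/4}(x)\setminus\{x\}}\frac{(y-x)^i(y-x)^j}{|y-x|^{n+1}}\di\mu_{ij}(y)\le C .
\]
\end{theorem}

\begin{proof}
Fix a small $\epsilon>0$. Among the initial velocities of geodesics from $x$, choose a maximal $\epsilon$-separated set $\{v_a\}$. It has at most $C\epsilon^{1-n}$ elements. By the density in Lemma \ref{l:geod}, every spherical cap of radius $\rho\in[4\epsilon,1]$ contains at least $c(\rho/\epsilon)^{n-1}$ of them. Let $V_a=\nabla u_a$ be the corresponding vector fields, and let $T_a$ be the tubes of radius $C\epsilon$ in Corollary \ref{c:tube}.

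Let $\epsilon\le r=|y-x|\le\tau/4$, let $\hat y=(y-x)/r$, and let $\sigma$ be a geodesic from $x$ to $y$. At least $cr^{1-n}$ of the $v_a$ make an angle at most $\epsilon/r$ with $\dot\sigma(0)$. For each of them, $y\in T_a$ by Lemma \ref{l:spread}, and
\[
V_a(y)=\frac{y-x}{\dist(x,y)}+O\Big(r^{1/2}+\frac\epsilon r\Big).
\]
Since $\mu\ge0$, we conclude that
\[
\int_{\{\epsilon\le r\le\tau/4\}}r^{1-n}\mu(\hat y,\hat y)\le C\sum_a\int_{T_a}\mu(V_a,V_a)+C\int_{\{\epsilon\le r\le\tau/4\}}r^{1-n}\Big(r+\frac{\epsilon^2}{r^2}\Big)\tr\mu .
\]
The first term is bounded by Corollary \ref{c:tube}. The second is bounded by summing \eqref{growth} over dyadic annuli. Let $\epsilon\to0$.
\end{proof}

\section{The Bianchi identity and proof of the main regularity results}\label{s:bianchi}

\subsection{Choice of chart}
If $f$ is constant, the initial chart is $g$-harmonic and we keep it. Otherwise we solve
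\[
g^{ij}\p_{ij}u^a+g^{ij}\p_if\,\p_ju^a=0\ \text{ in }B_s,\qquad u^a=x^a\ \text{ on }\p B_s .
\]
When $B_s$ is dilated to unit size, the first order coefficient has $L^q$ norm $O(s^{3/4})$. For a small $s=s(K,N,\iota)$, the $W^{2,q}$ estimate and a Neumann series therefore give a solution that is bounded in $W^{2,q}$ and $C^1$-close to the identity. This is a $2$-bi-Lipschitz $g$-harmonic chart $\Psi$. Since $\Delta u^a=-\langle\nabla f,\nabla u^a\rangle\in\bmo$, Proposition \ref{p:bmo} shows that $\p g$ and $\p f$ obey interior $\bmo$ bounds in this chart as well.

By the last assertion of Proposition \ref{p:mu}, the positivity of $\mu$ and \eqref{growth} carry over to $\Psi$. So does Theorem \ref{t:radial}: we have $D\Psi(y)(y-x)=\Psi(y)-\Psi(x)+O(|y-x|^{3/2})$, and the resulting error is summable by \eqref{growth}.

Now fix a point within distance $c$ of $x_0$. After an affine change it is the origin of $g$-harmonic coordinates $y$ with $g_{ij}(0)=\delta_{ij}$. Write $r=|y|$, $\hat y=y/r$, $L=L(g,f)$ and $S=\frac12(\tr L+\Delta_0f)$. After decreasing $\tau$, we have
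\begin{equation}\label{summary}
\|\p g\|_{\bmo(B_\tau)}+\|\p f\|_{\bmo(B_\tau)}+\sup_{s\le\tau}s^{1-n}\tr\mu(B_s)+\int_{B_\tau\setminus\{0\}}r^{1-n}\mu(\hat y,\hat y)\le C .
\end{equation}

\subsection{Testing against homogeneous kernels}
Let $\chi$ be a radially non-increasing smooth function supported in $B_\tau$ and equal to $1$ on $B_{\tau/2}$. For $\epsilon<\frac14$ put $\chi_\epsilon(y)=\chi(y)-\chi(y/\epsilon)$. A \emph{kernel} is a smooth function on $\R^n\setminus\{0\}$ that is homogeneous of degree $1-n$. For a distribution $T$ and a kernel $k$ we write
\[
[T,k]:=\langle T,\chi_\epsilon k\rangle,\qquad\text{and we put}\quad k_l:=y^lr^{-n}.
\]
Only finitely many kernels will be used. All $O(1)$ terms are uniform in $\epsilon$ and in the chosen point.

\begin{lemma}\label{l:bracket}
The following hold for every kernel $k$.
\begin{enumerate}
\item $[L_{ij},k]=[\mu_{ij},k]+O(1)=[-\frac12\Delta_0g_{ij}+\p_{ij}f,k]+O(1)$.
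\item If $Z$ is a smooth vector field on $\R^n\setminus\{0\}$, homogeneous of degree $2-n$, then $[L_{ij},\p_iZ^j]=[S,\Div Z]+O(1)$. In particular,
\begin{equation}\label{poho}
[\tr L,k]+[L_{ij},y^j\p_ik]=[S,k]+O(1).
\end{equation}
\item $[S,k_l]=[L_{il},k_i]$.
\item If $w=f$ or $w=g_{ij}$, then $\fint_{B_{\epsilon\tau}}|\p_lw|\le C\,|[\Delta_0w,k_l]|+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $|\chi_\epsilon k|\le Cr^{1-n}$ and $|\p(\chi_\epsilon k)|\le Cr^{-n}$. On $B_\tau$, the function $r^{1-n}$ lies in the dual of $L^{2n}$, and $r^{1/2-n}$ lies in the dual of $L^{4n}$. So $[T,k]=O(1)$ for negligible $T$, and Lemma \ref{l:lin} applies.

(2) Test \eqref{bianchi} against $\chi_\epsilon Z$. The terms in which $\chi_\epsilon$ is differentiated have the form $\langle\p_a\p_bw,\psi\rangle$. Here $w$ is $f$ or a component of $g$, and $\psi$ is supported in $B_s$ with $|\p\psi|\le Cs^{-n}$, where $s=\tau$ or $s=\epsilon\tau$. Such a term equals $-\int(\p_bw-(\p_bw)_{B_s})\p_a\psi$, which is $O(1)$ by \eqref{summary}. For \eqref{poho} take $Z=k(y)y$, whose divergence is $k$.

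(3) Let $G$ be the compactly supported smooth radial function with $G'(r)=\chi_\epsilon r^{1-n}$. Then $\p_lG=\chi_\epsilon k_l$. Test \eqref{bianchi} against $Ge_l$.

(4) We have $\Delta_0G=\chi_\epsilon'r^{1-n}=|S^{n-1}|(\rho_\epsilon-\rho_1)$, where $\rho_s$ is a probability density on $B_{s\tau}$ bounded by $Cs^{-n}$. Hence
\[
[\Delta_0w,k_l]=-|S^{n-1}|\int(\rho_\epsilon-\rho_1)\,\p_lw .
\]
The claim follows from the $\bmo$ bound in \eqref{summary}.
\end{proof}

\subsection{The unweighted case}
\begin{proof}[Proof of Theorem \ref{t:lip}]
Here $S=\frac12\tr L$. Taking $k=r^{1-n}$ in \eqref{poho} and using Lemma \ref{l:bracket}(1), we obtain
\[
\frac12\int\chi_\epsilon r^{1-n}\tr\mu=(n-1)\int\chi_\epsilon r^{1-n}\mu(\hat y,\hat y)+O(1)\le C .
\]
Since $\mu\ge0$, we have $|\mu_{ij}|\le\tr\mu$. Thus $[\Delta_0g_{ij},k_l]=-2[\mu_{ij},k_l]+O(1)=O(1)$. By Lemma \ref{l:bracket}(4), $\fint_{B_{\epsilon\tau}}|\p g|\le C$. This holds for all small $\epsilon$ and all centers near $x_0$, so $|\p g|\le C$ almost everywhere near $x_0$. Undoing the rescaling gives the stated estimate.

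The same argument applies around every point of $B_1(x_0)$. The components of any other harmonic chart solve $g^{ij}\p_{ij}u=0$ in an initial chart, so they are $C^{2,1/2}$ by Schauder theory. Therefore $g$ is locally Lipschitz in that chart too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:smooth}]
Normalize the chart of Theorem \ref{t:lip} by a linear map. For harmonic $u$, Schauder estimates bound $\p u(x)$ and $\p^2u(x)$ by $C\sup|u|$, and the Christoffel symbols are bounded.
\end{proof}

\subsection{The weighted case}
\begin{proof}[Proof of Theorem \ref{t:weight}(2)]
Write $A\simeq B$ if $|A-B|\le C\sqrt{\log(1/\epsilon)}$.

\step{1}{Terms with one radial index are small.}
Suppose that each $y^iW^j(y)$ is a kernel. By the Cauchy--Schwarz inequality for $\mu$ and \eqref{summary},
\[
|[\mu_{ij},y^iW^j]|\le C\Big(\int\chi_\epsilon r^{1-n}\mu(\hat y,\hat y)\Big)^{1/2}\Big(\int\chi_\epsilon r^{1-n}\tr\mu\Big)^{1/2}\le C\sqrt{\log(1/\epsilon)} .
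\]
Thus $[L_{ij},y^iW^j]\simeq0$. Then \eqref{poho} gives $[\tr L,k]\simeq[S,k]$. Using $\Delta_0f=2S-\tr L$ and Lemma \ref{l:bracket}(3), we get
\begin{equation}\label{Sf}
[\Delta_0f,k]\simeq[S,k]\quad\text{for every kernel }k,\qquad[S,k_l]\simeq0 .
\end{equation}

\step{2}{The estimate for $f$.}
By \eqref{Sf}, $[\Delta_0f,k_l]\simeq0$. Lemma \ref{l:bracket}(4) and \eqref{morrey} give
\begin{equation}\label{fmod}
\fint_{B_s}|f-f(0)|\le C\omega_{1/2}(s)\quad\text{for small }s.
\end{equation}
As the center is arbitrary, $f$ has modulus $C\omega_{1/2}$.

\step{3}{The estimate for $g$.}
Fix $i,j,l$, and put $k_*=-\frac n2y^iy^jy^lr^{-n-2}$. Consider the vector field
\[
Z=\tfrac12r^{-n}\big(y^iy^le_j+y^jy^le_i-y^iy^je_l\big),\qquad\Div Z=\delta_{ij}k_l+k_* .
\]
In $L_{ab}\p_aZ^b$, the terms in which $r^{-n}$ is differentiated have a radial index. The remaining terms add up to $L_{ij}k_l$. So Lemma \ref{l:bracket}(2), Step 1 and \eqref{Sf} yield
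\begin{equation}\label{Lk}
[L_{ij},k_l]\simeq[S,k_*].
\end{equation}

Next, let $G_0$ be a radial function on $\R^n\setminus\{0\}$ with $\p_aG_0=k_a$, and put
\[
k=\tfrac12\p_{il}(y^jG_0)=\tfrac12(\delta_{ij}k_l+\delta_{jl}k_i+\delta_{il}k_j)+k_* .
\]
Since $G_0$ is harmonic, $\Delta_0k=\p_{ij}k_l$. We have
\[
[\p_{ij}f,k_l]-[\Delta_0f,k]=\int(f-f(0))\big(\p_{ij}(\chi_\epsilon k_l)-\Delta_0(\chi_\epsilon k)\big)\di y .
\]
The second factor is supported in the two annuli $B_s\setminus B_{s/2}$ with $s=\tau$ and $s=\epsilon\tau$, where it is $O(s^{-n-1})$. By \eqref{fmod} and \eqref{Sf},
\[
[\p_{ij}f,k_l]\simeq[\Delta_0f,k]\simeq[S,k]\simeq[S,k_*].
\]
Subtracting this from \eqref{Lk} and using Lemma \ref{l:bracket}(1), we find $[\Delta_0g_{ij},k_l]\simeq0$. We conclude as in Step 2.
\end{proof}

\section{Examples and proof of the sharpness results}\label{s:examples}

Our examples are limits of smooth weighted metrics on $\R^n$. We use three facts recalled in \cite[Section 2.4 and Proposition 3.30]{HZ}. A complete smooth weighted manifold is $\RCD(-1,N)$ if
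\[
\Ric_{f,N}:=\Ric+\Hess_f-(N-n)^{-1}\di f\otimes\di f\ge-g ,
\]
where $f$ is constant if $N=n$. The $\RCD(-1,N)$ condition passes to pointed measured Gromov--Hausdorff limits, and so do lower bounds on the injectivity radius. Taking products with Euclidean spaces, it suffices to treat $n=2$ in parts (1) and (2) of Theorem \ref{t:sharp}, and $n=5$ in part (3). The obstructions below apply to the products without change.

In this section $\delta$ is the Euclidean metric, and $\zeta$ is a fixed radial cut-off function supported in $B_{10}$ and equal to $1$ on $B_5$. Constants are independent of the parameters $j,j_0,M$ introduced below.

\subsection{Injectivity radius and holonomy}
\begin{lemma}\label{l:inj}
Let $g$ be a smooth metric on $\R^n$ with $\frac12\delta\le g\le2\delta$. Suppose that every unit speed solution $\gamma:[0,1]\to\R^n$ of the geodesic equation satisfies $|\dot\gamma(t)-\dot\gamma(0)|\le\frac14$. Suppose also that the matrix of $\Rm(\cdot,\dot\gamma)\dot\gamma$ in a parallel orthonormal frame has a symmetric primitive $P$ with $\|P\|_{L^2(0,1)}<\frac12$. Then the injectivity radius is at least $\frac12$.
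\end{lemma}

\begin{proof}
The first condition excludes geodesic loops of length at most $1$. For a field $W\not\equiv0$ vanishing at both ends of a subinterval, the index form equals
\[
\int\big(|W'|^2+2\langle PW,W'\rangle\big)\ge(1-2\|P\|_{L^2})\|W'\|_{L^2}^2>0,
\]
because $\|W\|_{L^\infty}\le\|W'\|_{L^2}$. So there are no conjugate points, and Klingenberg's lemma applies.
\end{proof}

The next lemma is an obstruction to the existence of good charts. It is a quantitative relative of the Calabi--Hartman theorem on isometries \cite{CH}.

\begin{lemma}[Holonomy bound]\label{l:hol}
Let $g$ and $\tilde g$ be continuous metrics near $0\in\R^n$, both between $\frac12\delta$ and $2\delta$. Let $\Psi$ be a distance preserving homeomorphism between neighborhoods of $0$, with $\Psi(0)=0$. Suppose that $\tilde g$ has modulus $\omega=A\omega_\nu$, where $0\le\nu\le1$. Let $\gamma$ be a sufficiently short piecewise smooth loop, of length $l$, sufficiently close to $0$. Let $0<r\le l$, and suppose that on the $100r$-neighborhood of $\gamma$ the metric $g$ is smooth with $|\p g|^2+|\p^2g|\le H\le1/r$. Then its holonomy satisfies
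\[
|\Hol_\gamma-\Id|\le C(n)\,l\,\big(\omega(r)/r+Hr\big).
\]
\end{lemma}

\begin{proof}
Fix $x\in\gamma$. After a quadratic change of variables tangent to the identity at $x$, we have $\p g(x)=0$, and so $|\p g|\le CHr$ on $B_{50r}(x)$. Put $\bar\omega(s)=\omega(s)+Hrs$. For $y\in B_{2r}(x)$ and $s\le4r$, the map $\Psi|_{B_s(y)}$ is $(1+C\bar\omega(s))$-bi-Lipschitz for the constant metrics $g(y)$ and $\tilde g(\Psi(y))$. By polarization it preserves inner products of differences up to $Cs^2\bar\omega(s)$. Hence it is within $Cs\bar\omega(s)$ of an affine map, as observed by John \cite{J}.

Compare these affine maps at consecutive dyadic scales. It follows that $\Psi$ is differentiable at $y$, and that $D\Psi(y)$ is within $C\bar\omega(r)$ of the linear part of the affine map at scale $4r$. Thus $|D\Psi(y)-D\Psi(x)|\le C\bar\omega(r)$.

In these coordinates, parallel transport $\Pi$ along an arc of length at most $r$ from $x$ to $y$ is $\Id+O(Hr^2)$. Therefore $|D\Psi(y)\circ\Pi-D\Psi(x)|\le C\bar\omega(r)$, and this inequality does not depend on the coordinates used for $g$. Divide $\gamma$ into at most $2l/r$ such arcs and add. Since $D\Psi$ is a linear isometry at the base point, the lemma follows.
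\end{proof}

\subsection{A non-collapsed space that is not \texorpdfstring{$C^1$}{C1}}
\begin{proof}[Proof of Theorem \ref{t:sharp}(1)]
Let $x_j=(4^{-j},8^{-j})\in\R^2$ and $\lambda_j=16^{-j}$. Let $\rho_j\le C\lambda_j^{-2}$ be a smooth probability density supported in the disc $B_{\lambda_j}(x_j)$. For a small $\eta>0$ and a large $j_0$, put
\[
g=e^{2w}\delta,\qquad w=-\frac{\eta\,\zeta}{2\pi}\sum_{j\ge j_0}\lambda_j\,\rho_j*\log|\cdot| .
\]
Consider a partial sum. It satisfies $|w|\le C\eta$ and $|Dw|\le C\eta+C\eta\sum_j\lambda_j/(\lambda_j+|x-x_j|)\le C\eta$. Hence unit speed geodesics satisfy $|\ddot\gamma|\le C\eta$. The curvature lies in $[0,C\eta/\lambda_j]$ on the $j$-th disc, and is $O(\eta)$ outside the discs.

A geodesic of length $1$ meets at most two discs. Indeed, suppose it meets those with indices $i<j<k$, at points $p_i,p_j,p_k$. The centers lie on the graph of $t^{3/2}$. So the chord $p_jp_i$ has slope at least $2^{-i}-C4^{-i}$, and the chord $p_kp_j$ has slope at most $\frac34\,2^{-i}+C4^{-i}$. But the three points lie on an arc of length $C4^{-i}$, whose chords have directions within $C4^{-i}$ of one another. This is impossible for large $j_0$.

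The integral of the absolute curvature along such a geodesic is therefore at most $C\eta$, and Lemma \ref{l:inj} applies. The partial sums converge uniformly. Hence $(\R^2,g)$ is a non-collapsed $\RCD(-1,2)$ space with injectivity radius at least $\frac12$.

By the Gauss--Bonnet formula, the holonomy around the boundary of the $j$-th disc is a rotation by $\eta\lambda_j$. Suppose that $g$ is $C^1$ in some chart around $0$. After a linear and a quadratic change of that chart, its Lipschitz constant $A$ is as small as we wish near $0$. Lemma \ref{l:hol}, with $\nu=0$ and $r\to0$, gives $\eta\le CA$. This is a contradiction.
\end{proof}

\subsection{Reduction to a linear problem}
For a compactly supported symmetric tensor $h$ and a unit vector $v$, let
\[
\mathcal X_vh(x)=\int_\R h_{x+tv}(v,v)\di t .
\]
The linearization of $\langle\Rm(\xi,v)v,\xi\rangle$ at $\delta$ in the direction $h$ is $-\frac12(\p_\xi^2h_{vv}+\p_v^2h_{\xi\xi}-2\p_v\p_\xi h_{v\xi})$. Its integral along the line $x+\R v$ is $-\frac12\p_\xi^2\mathcal X_vh(x)$. This motivates the first condition below.

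\begin{definition}[Lens]
A \emph{lens} with constant $C_0$ is a pair $(h,\varphi)$, consisting of a smooth symmetric tensor supported in $B_{10}$ and a smooth function on $\R^n$, such that:
\begin{enumerate}
\item[(L1)] $|D^2\mathcal X_vh|\le C_0$ for every unit vector $v$;
\item[(L2)] $L(h,\varphi)\ge-C_0\delta$ on $B_{10}$, while $D^2\varphi\ge0$ and $|D\varphi|\le C_0$ outside $B_{10}$.
\end{enumerate}
Its \emph{size} is $\Lambda=2+\|h\|_{C^3}+\|\varphi\|_{C^1(B_{10})}$.
\end{definition}

\begin{proposition}[Gluing of lenses]\label{p:glue}
Let $N>n$, and let $(h_j,\varphi_j)$ be lenses with a common constant $C_0$ and sizes $\Lambda_j$. Put $x_j=2^{-j}e_1$, $\lambda_j=4^{-j}\Lambda_j^{-2}$ and $\bar\varphi_j=\varphi_j+2000(C_0+1)\sqrt{1+|x|^2}$. If $j_0$ is large, then
\[
g=\delta+\sum_{j\ge j_0}2^{-j}\lambda_j\,h_j\Big(\frac{x-x_j}{\lambda_j}\Big),\qquad f=\sum_{j\ge j_0}2^{-j}\lambda_j\,\bar\varphi_j\Big(\frac{x-x_j}{\lambda_j}\Big)
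\]
define an $\RCD(-1,N)$ structure on $\R^n$ with injectivity radius at least $\frac12$.
\end{proposition}

\begin{proof}
The first series converges uniformly and the second locally uniformly, so it suffices to treat partial sums. The balls $U_j=B_{10\lambda_j}(x_j)$ are disjoint. Outside them, $g=\delta$, $D^2f\ge0$ and $|Df|\le C2^{-j_0}$, so $\Ric_{f,N}\ge-g$. On $U_j$ we have $|\p^m(g-\delta)|\le C\Lambda_j\lambda_j^{1-m}$ for $m\le3$, and $|Df|\le C\Lambda_j$. Also $L(h_j,\bar\varphi_j)\ge\delta$ on $B_{10}$, and the other summands of $f$ are convex on $U_j$. Therefore, on $U_j$,
\[
\Ric_{f,N}=L(g-\delta,f)+O(\Lambda_j^2)\ge(2^{-j}\lambda_j^{-1}-C\Lambda_j^2)\delta=(2^j-C)\Lambda_j^2\,\delta\ge0 .
\]

Let $\gamma:\R\to\R^n$ be a unit speed solution of the geodesic equation. As long as $|\dot\gamma-\dot\gamma(0)|\le\frac14$, the times at which $\gamma\in U_j$ lie in an interval of length $C\lambda_j$. The total change of velocity is then at most $C\sum_j\Lambda_j\lambda_j<\frac18$. By continuity this holds for all times.

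For each $U_j$ that is met, choose a time $t_j$ with $\gamma(t_j)\in U_j$. Choose an interval $J_j\ni t_j$ of length $C\lambda_j$, outside of which both $\gamma$ and its tangent line at $t_j$ avoid $U_j$. These intervals are disjoint. On $J_j$ the velocity and a parallel frame vary by $O(\Lambda_j\lambda_j)$, and $\gamma$ stays within $O(\Lambda_j\lambda_j^2)$ of the tangent line. Hence the matrix $R(t)$ of $\Rm(\cdot,\dot\gamma)\dot\gamma$ differs by $O(\Lambda_j^2)$ from the linearized curvature along that line. By (L1),
\[
\Big|\int_{J_j}R\di t\Big|\le C2^{-j}+C\Lambda_j^2\lambda_j\le C2^{-j}.
\]
Thus $P(t)=\int_{-\infty}^tR$ is $O(2^{-j_0})$ outside the intervals $J_j$, and it is $O(\Lambda_j)$ on $J_j$. So $\|P\|_{L^2(0,1)}^2\le C4^{-j_0}+C\sum_j\Lambda_j^2\lambda_j$ is small, and Lemma \ref{l:inj} applies.
\end{proof}

\subsection{The modulus of the density}
\begin{proof}[Proof of Theorem \ref{t:sharp}(2)]
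We work on $\R^2$ with coordinates $x=(x^1,x^2)$, where $L(w\delta,\varphi)=D^2\varphi-\frac12(\Delta_0w)\delta$. For large $M$, put
\[
\epsilon=e^{-M},\qquad a=M^{-1/2},\qquad\varrho=\sqrt{\epsilon^2+|x|^2},\qquad F=x^1\log\varrho .
\]
We claim that
\[
h=w\delta,\qquad w=\zeta\,(aF-2a^2\varrho),\qquad\varphi=a\zeta F+2\varrho
\]
is a lens whose constant is independent of $M$.

The terms involving derivatives of $\zeta$ are bounded. On $B_5$,
\[
L(h,\varphi)=aT+2D^2\varrho+a^2(\Delta_0\varrho)\delta,\qquad T=D^2F-\tfrac12(\Delta_0F)\delta .
\]
In the orthonormal polar frame, $D^2\varrho=\operatorname{diag}(\epsilon^2\varrho^{-3},\varrho^{-1})$. The diagonal entries of $T$ are $\pm x^1\epsilon^2\varrho^{-4}$, and its off-diagonal entry has absolute value at most $\varrho^{-1}$. So the diagonal entries of $L(h,\varphi)$ are at least $a^2/\varrho$ and $1/\varrho$, and the off-diagonal entry has absolute value at most $a/\varrho$. Hence $L(h,\varphi)\ge0$ on $B_5$, and (L2) follows.

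In the frame $(v,v^\perp)$, the only non-zero entry of $D^2\mathcal X_vh$ is the integral of $\Delta_0w$ along the line $t\mapsto bv^\perp+tv$. We have $\Delta_0F=x^1m(|x|)$ with $|m|\le4\varrho^{-2}$. The part of $\zeta\Delta_0F$ that is odd in $t$ integrates to zero, and the even part is bounded by $4|b|/(b^2+t^2)$. Also $0\le\Delta_0\varrho\le2/\varrho$, so $a^2\zeta\Delta_0\varrho$ has integral at most $Ca^2M=C$. This proves (L1).

Apply Proposition \ref{p:glue} to these lenses with parameters $M_j\ge j$. Their sizes satisfy $\log\Lambda_j\le CM_j$. With $r_j=\lambda_je^{-M_j}$ we get
\[
|f(x_j+r_je_1)-f(x_j)|\ge(2^{-j}\sqrt{M_j}-C)\,r_j,\qquad\log(1/r_j)\le CM_j .
\]
If $M_j$ is large enough, the left-hand side of the first inequality is at least $c2^{-j}\omega_{1/2}(r_j)\ge j\,\omega(2r_j)$. Since $x_j\to0$, the proof is complete.
\end{proof}

\subsection{A space with no Lipschitz Riemannian structure}
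The last part of Theorem \ref{t:sharp} rests on the following construction. We write points of $\R^5$ as $x=(s,z,y)\in\R\times\R^2\times\R^2$, and we put $\vartheta=y_1\di y_2-y_2\di y_1$.

\begin{proposition}\label{p:blind}
For every large power of two $M$ there is a lens $(h,\varphi)$ on $\R^5$, with constant independent of $M$ and with $\log\Lambda\le CM\log M$, such that
\[
h=A\,(\di s\otimes\vartheta+\vartheta\otimes\di s)+w\delta
\]
for some functions $A$ and $w$. Moreover, there is a polygonal loop $\gamma\subset B_5\cap\{y=0\}$, of length between $1$ and $C$, with
\[
\oint_\gamma A\di s\ge c\sqrt M\log^{-4}M .
\]
\end{proposition}

\begin{proof}
Put $\beta=1/M$ and $a=M^{-1/2}\log^{-4}M$.

\step{1}{A profile with vanishing line integrals.}
Take $0\le H\in C_c^\infty((\frac14,1))$ with $H\not\equiv0$. For $Y\in\R^4$ put $\eta(Y)=\int_0^\infty H'(|Y|^2+t^2)\di t$. This function is smooth and supported in the open unit ball. Its integral along a line at distance $b$ from the origin is $-\frac\pi2H(b^2)$. In particular,
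\begin{equation}\label{vanish}
\text{$\eta$ has integral zero along every line that meets $B_{1/2}$.}
\end{equation}
Since $\eta(0)=\frac14\int H(t)t^{-3/2}\di t>0$, we may assume that $\eta(0)=1$. Fix $\kappa\le\frac1{16}$, with $1/\kappa$ an integer, such that $\eta\ge\frac12$ on $\bar B_{4\kappa}$.

\step{2}{A tree of segments.}
For $0\le k\le M$ let $\alpha_k=\beta\,(k,(-1)^k)\in\R^2$. Then $|\alpha_k|\le2$ and $|\alpha_{k+1}-\alpha_k|\le3\beta$. A \emph{segment} $Q$ of level $k$ consists of an open interval $I_Q$ and an affine map $z_Q:\R\to\R^2$ with slope $\alpha_k$. We write
\begin{gather*}
\rho_Q(s)=\Dist(s,\R\setminus I_Q),\qquad l_Q=\tfrac14\beta|I_Q|,\qquad p_Q(s)=(s,z_Q(s),0),\\
Y_Q(x)=(z-z_Q(s),y)\in\R^4,\qquad\Omega_Q=\{x:|Y_Q(x)|<\beta\rho_Q(s)\}.
\end{gather*}

The root has level $0$, interval $(0,1)$ and map $s\mapsto s\alpha_0$. Let $Q$ have level $k<M$. Cut $\{\rho_Q\ge\beta|I_Q|\}$ at the points where $\rho_Q/|I_Q|$ is a power of two, and cut each piece into $1/\kappa$ equal parts. Each resulting open interval is the interval of a \emph{child} $Q'$ of level $k+1$, whose map $z_{Q'}$ agrees with $z_Q$ at the midpoint of $I_{Q'}$.

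There are at most $C\log M$ children, and their intervals have total length $(1-2\beta)|I_Q|$. We have $|I_{Q'}|\le\kappa\rho_Q$ on $I_{Q'}$, and $\kappa\beta l_Q\le l_{Q'}\le\kappa l_Q$. On $\Omega_{Q'}$,
\begin{equation}\label{nest}
|Y_Q|\le|Y_{Q'}|+|z_{Q'}-z_Q|\le2\beta|I_{Q'}|\le2\kappa\beta\rho_Q(s)\le4\kappa l_Q .
\end{equation}
In particular $\Omega_{Q'}\subset\Omega_Q$.

\step{3}{Definition of the lens and of the loop.}
Let $\chi\ge0$ be smooth and supported in $(\frac14,\frac34)$, with integral $1$. Let $\chi_Q$ be its composition with the increasing affine map of $I_Q$ onto $(0,1)$. Put $A_Q=\chi_Q(s)\,\eta(Y_Q/l_Q)$, which has compact support in $\Omega_Q$. With $\epsilon=\min_Ql_Q$ and a large constant $C_1$, define
\begin{gather*}
A=a\sum_QA_Q,\qquad\phi=C_1a^2\sum_Q\int_{I_Q}\big(1+l_Q^{-2}|x-p_Q(t)|^2\big)^{-3/2}\di t,\\
h'=A\,(\di s\otimes\vartheta+\vartheta\otimes\di s),\qquad h=h'+\zeta\phi\,\delta,\qquad\varphi=\tfrac32\zeta\phi+\sqrt{\epsilon^2+|y|^2}.
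\end{gather*}
Then $\Lambda\le C\epsilon^{-3}$, so $\log\Lambda\le CM\log M$. Outside $B_5$, the $C^2$ norm of $\phi$ is at most $Ca^2\sum_Ql_Q^3|I_Q|\le C$.

For $s\in(0,1)$ let $p(s)=p_Q(s)$, where $Q$ is the segment of highest level with $s\in I_Q$. The total variation of $p$ is at most $C+C\beta\sum_Q|I_Q|\le C$. Fill its jumps by straight segments, on which $\di s=0$. Close the curve by a polygonal path of bounded length in $B_5\cap\{y=0\}$ that avoids $\supp A$. This is the loop $\gamma$. By \eqref{nest}, $A_Q(p(s))\ge\frac12\chi_Q(s)$ for every $Q$. Hence
\[
\oint_\gamma A\di s\ge\frac a2\sum_Q|I_Q|=\frac a2\sum_{k=0}^M(1-2\beta)^k\ge c\,aM .
\]

\step{4}{Verification of \textup{(L2)}.}
In dimension five, $L(\phi\delta,\frac32\phi)=-\frac12(\Delta_0\phi)\delta$. It therefore suffices to prove that
\begin{equation}\label{pos}
L(h',0)-\tfrac12(\Delta_0\phi)\delta+D^2\sqrt{\epsilon^2+|y|^2}\ge0 .
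\end{equation}
Since $\Delta_0(1+|x|^2)^{-3/2}=-15(1+|x|^2)^{-7/2}$, we have $-\Delta_0\phi\ge0$ everywhere, and $-\Delta_0\phi\ge cC_1a^2/l_Q$ on $\supp A_Q$.

Consider a point with $y\ne0$ that lies in some $\supp A_Q$. Let $l$ be the least $l_Q$ among these $Q$, and let $e$ be the unit angular vector in the $y$-plane. These $Q$ form a chain in the tree, so $|D^2h'|\le Ca/l$ at the point. The reflection of the $y$-plane that fixes the point reverses both $e$ and $h'$. Hence only the mixed components of $L(h',0)$ between $e$ and $e^\perp$ survive, and
\[
|L(h',0)(\xi,\xi)|\le\frac{Ca}l|\xi\cdot e|\,|\xi|\le\frac{(\xi\cdot e)^2}{2l}+\frac{Ca^2}l|\xi|^2 .
\]
As $\epsilon\le l$ and $|y|\le l$, the last term in \eqref{pos} is at least $e\otimes e/(2l)$. So \eqref{pos} holds if $C_1$ is large. It extends to $\{y=0\}$ by continuity.

\step{5}{A line meets few branches of the tree.}
Fix a line $\ell$ with unit direction $v=(v_s,v_z,v_y)$, and let $\mathcal T$ be the subtree of all $Q$ with $\Omega_Q\cap\ell\neq\emptyset$. Suppose that $\mathcal T$ contains two children $Q_1,Q_2$ of level $k$ with the same parent $Q$. Choose $(s_i,z_i,\cdot)\in\ell\cap\Omega_{Q_i}$. Then $s_1\ne s_2$, and
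\[
z_i=z_Q(s_i)+t_i(\alpha_k-\alpha_{k-1})+\xi_i,\qquad|\xi_1|+|\xi_2|\le\beta\big(\rho_{Q_1}(s_1)+\rho_{Q_2}(s_2)\big)\le\beta|s_1-s_2|,
\]
for some $t_i\in\R$ and $\xi_i\in\R^2$. Thus $v_z/v_s=(z_2-z_1)/(s_2-s_1)$ lies within $\beta$ of the line through $\alpha_{k-1}$ and $\alpha_k$. For $k$ of a fixed parity these lines are parallel, with spacing $4\beta/\sqrt5$. So $\mathcal T$ branches at no more than four levels. Consequently,
\begin{equation}\label{count}
\text{$\mathcal T$ has at most $C\log^4M$ leaves, and at most $C\log^4M$ elements of each level.}
\end{equation}

Put $w_k=(v_z-v_s\alpha_k,v_y)$ and $b_k=\min\{1,\beta/|w_k|\}$. For $Q$ of level $k$ we have $Y_Q(x+tv)=Y_Q(x)+tw_k$. If $|v_s|\le\frac14$, then $|w_k|\ge c$ for all $k$. Otherwise the first coordinates of the $w_k$ form an arithmetic progression with step at least $\beta/4$ in absolute value. In both cases,
\begin{equation}\label{sumb}
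\sum_{k=0}^Mb_k\le C\log M .
\end{equation}

\step{6}{On $\ell$ we have $|D^2\mathcal X_vh'|\le Ca\log^5M$.}
We have
\[
\mathcal X_vh'=2av_s\sum_Q(y\wedge v_y)\,\Phi_Q,\qquad\Phi_Q(x)=\int A_Q(x+tv)\di t .
\]
Each summand is invariant under translation along $v$, so it can be estimated at any point of $\ell$. It vanishes near $\ell$ if $Q\notin\mathcal T$, and it vanishes identically if $v_y=0$.

Let $Q\in\mathcal T$ have level $k$, and let $x\in\ell\cap\Omega_Q$. Then $|y|\le2l_Q$ and $|v_y|\le|w_k|$. Only the times $|t|\le3l_Q/|w_k|$ contribute to $\Phi_Q$ and its derivatives at $x$. Hence
\begin{equation}\label{Phi}
|D^m\Phi_Q(x)|\le Cl_Q^{1-m}/|w_k|\quad(m=1,2),\qquad\text{and so}\qquad|D^2((y\wedge v_y)\Phi_Q)(x)|\le C .
\end{equation}

If $Q$ is not a leaf of $\mathcal T$, then by \eqref{nest} we can choose $x$ with $|Y_Q(x)|<l_Q/2$. By \eqref{vanish}, subtracting the constant $\chi_Q(s(x))$ from $\chi_Q$ does not change $\Phi_Q$ near $x$. The difference is $O(b_k)$ in the relevant range of $t$, and its derivatives of order $m\ge1$ are $O(\beta l_Q^{-m})=O(b_kl_Q^{-m})$. So \eqref{Phi} improves by the factor $Cb_k$. Summing over $\mathcal T$ and using \eqref{count} and \eqref{sumb} proves the claim.

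\step{7}{We have $\int_\ell|D^2\phi|\le Ca^2M\log^7M$.}
Direct integration gives
\[
\int_\ell|D^2\phi|\le Ca^2\sum_QE_Q,\qquad E_Q:=\int_{I_Q}\frac{l_Q^3\di s}{(l_Q+\Dist(p_Q(s),\ell))^4}.
\]
Let $Q$ have level $k$. The component of $p_Q'$ orthogonal to $v$ has norm $|p_Q'\wedge v|\ge|w_k|$. Therefore $E_Q\le C\min\{1/\beta,1/|w_k|\}=CMb_k$.

Suppose that $Q$ has a parent $Q^-\notin\mathcal T$. By \eqref{nest}, $\Omega_{Q^-}$ contains the ball of radius $c\beta\rho_{Q^-}(s)\ge cl_Q$ around each point $(s,z,y)$ of $\Omega_Q$. So $\Dist(\Omega_Q,\ell)\ge cl_Q$. If $Q'$ is a descendant of $Q$ and $s\in I_{Q'}$, then $p_{Q'}(s)\in\Omega_Q$, and $|p_{Q'}(s)-p_Q(s)|\le2l_Q$. Hence
\[
\Dist(p_{Q'}(s),\ell)\ge c\big(l_Q+\Dist(p_Q(s),\ell)\big).
\]
For fixed $s$, the numbers $l_{Q'}^3$ add up to at most $Cl_Q^3$. So the sum of $E_{Q'}$ over all descendants of $Q$ is at most $CE_Q$.

Call a segment \emph{exposed} if its level is at most $1$ or its grandparent belongs to $\mathcal T$. Every other segment descends from an exposed segment whose parent is not in $\mathcal T$, namely its last exposed ancestor. Thus, up to a constant factor, it suffices to sum $E_Q$ over exposed segments. By \eqref{count} there are at most $C\log^6M$ of these of each level. Now \eqref{sumb} proves the claim.

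By the choice of $a$, the bounds in Steps 6 and 7 are $O(1)$. Since $|D^2\mathcal X_v(\zeta\phi\delta)|\le\int_\ell|D^2(\zeta\phi)|$ on $\ell$, condition (L1) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}(3)]
Apply Proposition \ref{p:glue} to the lenses of Proposition \ref{p:blind}, with $M_j=2^{j^2}$. The resulting metric is smooth outside $0$. Let $\gamma_j$ be the image of the $j$-th loop under $x\mapsto x_j+\lambda_jx$. Its length is comparable to $\lambda_j$.

Up to an error $O(\Lambda_j^2\lambda_j^2)=O(\lambda_j)$, the matrix $\Id-\Hol_{\gamma_j}$ is the integral of the linearized Christoffel symbols along $\gamma_j$. At points of $\{y=0\}$, and for $\xi$ tangent to this subspace, the $(y_1,y_2)$ entry of these symbols for the lens is
\[
\tfrac12\big(\p_\xi h_{y_1y_2}+\p_{y_2}h_{\xi y_1}-\p_{y_1}h_{\xi y_2}\big)=-A\di s(\xi).
\]
Therefore
\[
|\Hol_{\gamma_j}-\Id|\ge\lambda_j\big(c\,2^{-j}\sqrt{M_j}\log^{-4}M_j-C\big).
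\]

Suppose that in some chart around $0$ the metric has modulus $O(\omega_\nu)$, with $0\le\nu<\frac12$. Normalize that chart by an affine map, and apply Lemma \ref{l:hol} with $r=\lambda_j^2$ and $H=1/r$. Since $\log(1/\lambda_j)\le CM_j\log M_j$, we obtain
\[
2^{-j}\sqrt{M_j}\log^{-4}M_j\le C(M_j\log M_j)^\nu
\]
for all large $j$, with $C$ depending on the chart. This is false for $M_j=2^{j^2}$.
\end{proof}

\subsection{Harmonic charts of a weighted plane}\label{ss:flat}
Finally, we show that $g$-harmonic charts cannot be replaced by harmonic charts in Theorem \ref{t:weight}(2). On the flat plane with polar coordinates $(r,t)$, let $f=r(1+\frac18\cos3t)$. This function is convex and Lipschitz. By mollification, the weighted plane is $\RCD(K,3)$ for some $K$, and its injectivity radius is infinite.

In any harmonic chart around $0$, some linear combination $u$ of the coordinates has $Du(0)=e_1$. Since $u\in C^{1,1/2}$,
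\[
\Delta_0u=Df\cdot Du=\cos t+\tfrac14\cos2t-\tfrac18\cos4t+O(r^{1/2}).
\]
The first and third terms are Laplacians of functions that are homogeneous of degree two. The second is the Laplacian of $\frac1{16}r^2\log r\cos2t$. A solution of $\Delta_0u_1=O(r^{1/2})$ satisfies $Du_1=Du_1(0)+O(r)$. Hence
\[
|\nabla u|^2=1+\tfrac14\,r\log r\cos t+O(r).
\]
The left-hand side is a constant linear combination of the coefficients $g^{ij}$ of the chart. So the modulus $\omega_1$ in Theorem \ref{t:weight}(1) cannot be improved.

\end{document}
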